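# A positive proportion of gaps between zeta zeros exceed 11/3 times the mean spacing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assuming the Riemann Hypothesis, we prove that a positive proportion of the gaps between consecutive zeros of the Riemann zeta-function exceed $11/3=3.666\ldots$ times the mean spacing. The best previous bound, even for infinitely many gaps, was $3.63846723$. The new ingredient is an integral inequality that recovers a term discarded by the Montgomery–Odlyzko method.

## 1. Introduction

Let $0<\gamma_1\le\gamma_2\le\cdots$ be the positive ordinates of the zeros of $\zeta(s)$, counted with multiplicity, and put

$$\lambda=\limsup_{n\to\infty}\frac{(\gamma_{n+1}-\gamma_n)\log\gamma_n}{2\pi},\qquad \mu=\liminf_{n\to\infty}\frac{(\gamma_{n+1}-\gamma_n)\log\gamma_n}{2\pi}.$$

We assume the Riemann Hypothesis (RH) throughout.

**Previous results.** Refining the method of Montgomery and Odlyzko [MO], Feng and Wu [FW] proved $\lambda>2.7327$ and $\mu<0.5154$. The bound for $\lambda$ was raised to $2.766$ by Bredberg [Br], to $2.9$ by Bui [Bu], and to $3.18$ by Bui and Milinovich [BM]. The current record, due to Durkan and Pearce-Crump [DP], is

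$$\lambda>3.63846723 .$$

These results give infinitely many large gaps. For a positive proportion of gaps, the best constant I know of is $1.6989$, due to Wu [Wu].

For small gaps, Inoue [In] proved $\mu<0.50895$. Bondarenko and Heap [BH], and independently Durkan and Pearce-Crump [DP], then proved $\mu\le 1/2$. The present paper concerns large gaps and does not improve the bound for $\mu$.

**Theorem.** *Assume RH. There are constants $L>11/3$ and $c_0>0$ such that, for all sufficiently large $T$,*

$$\#\Big\{n:\ T\le\gamma_n<\gamma_{n+1}\le 2T,\ \ \gamma_{n+1}-\gamma_n>\frac{2\pi L}{\log T}\Big\}\ \ge\ c_0\,T\log T .$$

*In particular, $\lambda>11/3$.*

**The new idea.** Rescale the zeros to have mean spacing one. If every gap is at most $L$, the windows of length $L$ centred at the zeros cover the line. For any real function $F$, the sum of the integrals of $F^2$ over the windows is then at least $\int F^2$. The Montgomery–Odlyzko method seeks a resonator $F$ that violates this inequality.

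The difference between the two sides is the integral of $F^2$ over the overlaps of consecutive windows, and that method bounds it below by zero. We bound it below using the values of $F$ and $F'$ at the ends of each overlap, with a small correction involving $F''$ (Lemma 1). These ends are fixed translates of zeros, so the new terms can still be averaged by the explicit formula. For our resonator the classical criterion fails at $L=11/3$, while the new criterion succeeds.

**Credits.** Resonators indexed by reduced fractions are taken from [DP]. So is the device of removing small primes to obtain a positive proportion, which is used there for small gaps. Coefficients depending on $\sum_{p\mid m}\log^2p$ go back, in an equivalent form, to [FW]. The use of integral inequalities between consecutive zeros is in the spirit of Hall [Ha], although our function does not vanish at the zeros.

**Standard results used.** Write $\hat g(\xi)=\int g(t)e^{-it\xi}dt$. If $g$ is analytic and $O((1+|z|)^{-2})$ in the strip $|\operatorname{Im}z|\le1$, the Guinand–Weil formula (see [GG, Lemma 1]) states that

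$$\sum_\gamma g(\gamma)=g(\tfrac i2)+g(-\tfrac i2)+\frac1{2\pi}\int g(t)\Omega(t)\,dt-\frac1{2\pi}\sum_{n\ge2}\frac{\Lambda(n)}{\sqrt n}\big(\hat g(\log n)+\hat g(-\log n)\big). \tag{1}$$

Here $\gamma$ runs over ordinates of both signs, and $\Omega(t)=\operatorname{Re}\frac{\Gamma'}{\Gamma}(\frac14+\frac{it}2)-\log\pi$.

We also use Littlewood's theorem that $\gamma_{n+1}-\gamma_n\to0$ [Ti, §§9.11–9.12], and Fujii's bounds [Ti, §9.25]

$$\int_0^{4T}\Big(N\big(t+\tfrac1{\log T}\big)-N(t)\Big)^{2k}dt\ll_kT,\qquad \sum_{\gamma_n\le 2T}(\gamma_{n+1}-\gamma_n)^2\ll\frac T{\log T}. \tag{2}$$

## 2. An inequality for the overlaps

Put $\kappa=1.93$.

**Lemma 1.** *Let $\alpha\le\beta$ and $\ell>0$, and let $F$ be a real $C^2$ function. Then*

$$\int_\alpha^\beta\big(F^2+\ell^4F''^2\big)\,dx+\kappa\ell^3\big(F'(\alpha)^2+F'(\beta)^2\big)\ \ge\ 2\ell^2\big(F(\beta)F'(\beta)-F(\alpha)F'(\alpha)\big).$$

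*Proof.* The case $\alpha=\beta$ is trivial. After translating and scaling, we may assume that $\ell=1$ and $[\alpha,\beta]=[-h,h]$. Neither side contains cross terms between the even and odd parts of $F$. It therefore suffices to show, for $F$ even or odd, that

$$\int_0^h(F^2+F''^2)\,dx\ \ge\ 2F(h)F'(h)-\kappa F'(h)^2 .$$

Let $\omega=e^{i\pi/4}$. Take $\varphi(x)=\sinh\omega x$ if $F$ is odd, and $\varphi(x)=\cosh\omega x$ if $F$ is even. Since $\varphi''=i\varphi$, integration by parts gives

$$\int_0^h(F''-iF)\varphi\,dx=F'(h)\varphi(h)-F(h)\varphi'(h),\qquad \int_0^h|\varphi|^2dx=\operatorname{Im}\big(\varphi'(h)\overline{\varphi(h)}\big).$$

The second identity shows that $\varphi'(h)\neq0$. Write $\varphi(h)/\varphi'(h)=\sigma-i\tau$. Then $\int_0^h|\varphi|^2=\tau|\varphi'(h)|^2$, so $\tau>0$. By Cauchy–Schwarz and the arithmetic–geometric mean inequality,

$$\int_0^h(F^2+F''^2)\,dx\ \ge\ \frac{(F(h)-\sigma F'(h))^2}{\tau}+\tau F'(h)^2\ \ge\ 2F(h)F'(h)-2\sigma F'(h)^2 .$$

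It remains to prove $2\sigma\le\kappa$. With $\theta=\sqrt2\,h$ we have $2\sigma=\sqrt2\,k_\pm(\theta)$, where

$$k_\pm(\theta)=\frac{\sinh\theta\pm\sin\theta}{\cosh\theta\pm\cos\theta},\qquad k_\pm'(\theta)=\frac{2(1\pm\cosh\theta\cos\theta)}{(\cosh\theta\pm\cos\theta)^2},$$

and the upper sign corresponds to odd $F$. Both functions tend to $0$ as $\theta\to0$ and to $1$ as $\theta\to\infty$. At a critical point, $\pm\cos\theta=-1/\cosh\theta$ and $|\sin\theta|=\tanh\theta$, so

$$k_\pm(\theta)\le\frac{\sinh\theta+\tanh\theta}{\cosh\theta-1/\cosh\theta}=\coth\frac\theta2 .$$

On $[0,1.87]$ the function $\cosh\theta\cos\theta$ decreases strictly from $1$ to a value greater than $-0.98$. Every positive critical point therefore exceeds $1.87$, and $2\sigma\le\sqrt2\coth(0.935)<1.93$. ∎

## 3. The resonator and its mean values

Fix $\delta\in(0,1/10)$. Implied constants may depend on $\delta$. Put $H=T^{1-\delta/2}$ and

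$$w(t)=\frac1{\sqrt\pi H}\int_{5T/4}^{7T/4}e^{-(t-\tau)^2/H^2}d\tau .$$

The function $w$ is entire, and $0<w\le1$ on $\mathbb R$. It satisfies $\hat w(0)=T/2$ and $|\hat w(\xi)|\le\frac T2e^{-H^2\xi^2/4}$. Outside $[T,2T]$, it and its derivatives are smaller than any fixed negative power of $T+|t|$. Comparing the integrands gives

$$w(t')=\big(1+O(T^{\delta-1})\big)w(t)\qquad(t,t'\in[T,2T],\ |t-t'|\le1). \tag{3}$$

**Lemma 2.** *Let $r=h/k$, where $h,k\le T^{1-\delta}$ are positive integers. Set $\Lambda=0$ at non-integers. Then*

$$\frac2T\int w(t)r^{it}dt=\mathbf 1_{r=1}+O(T^{-10}),$$

$$\frac{4\pi}{T\log T}\sum_\gamma w(\gamma)r^{i\gamma}=\mathbf 1_{r=1}\Big(1+O\Big(\frac1{\log T}\Big)\Big)-\frac{\Lambda(r)r^{-1/2}+\Lambda(1/r)r^{1/2}}{\log T}+O(T^{-10}).$$

*Proof.* If $n\ge1$ is an integer and $nr^{\pm1}\ne1$, then $|\log(nr^{\pm1})|\ge\frac12T^{\delta-1}=T^{\delta/2}/(2H)$. The case $n=1$ proves the first formula.

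For the second, apply (1) to $g(z)=w(z)r^{iz}$. The terms $g(\pm i/2)$ are negligible. The integral against $\Omega$ is $\frac T2\log T+O(T)$ if $r=1$. Otherwise it is negligible by repeated integration by parts, since $(w\Omega)^{(j)}\ll_j H^{-j}\log T$ on $[T,2T]$.

In the sum over $n$, the terms $n=r^{\pm1}$ give the stated main term. The others are negligible by the bound for $\hat w$: use the spacing estimate above for $n\le T^2$, and $|\log(nr^{\pm1})|\ge\frac12\log n$ for $n>T^2$. ∎

Define the polynomial

$$\psi(y,S)=7+36y-40y^2-(31+105y)S+32S^2 .$$

For $0\le y\le1$ we have $3\le 7+36y-40y^2\le15.1$ and $(31+105y)(1-y)^2<34$. Hence

$$|\psi(y,S)|\le48\qquad\big(0\le y\le1,\ \ 0\le S\le(1-y)^2\big). \tag{4}$$

Let $\eta:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,\delta]$ and to $1$ on $[2\delta,\infty)$. Put $\psi_\delta(y,S)=\eta(y)\psi(y,S)$. For primes $p$ and squarefree $m$, set

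$$v_p=\frac{2\log p}{\log T},\quad y_m=1-\sum_{p\mid m}v_p,\quad S_m=\sum_{p\mid m}v_p^2,\quad b(m)=\psi_\delta(y_m,S_m)\prod_{p\mid m}\frac{2\eta(v_p)}{\sqrt p}.$$

Put $b(m)=0$ for all other $m$. If $b(m)\ne0$, then $m\le T^{(1-\delta)/2}$, and $m$ has at most $1/\delta$ prime factors, all larger than $T^{\delta/2}$.

Our resonator, in the rescaled variable $x=t\log T/2\pi$, is

$$F(x)=\sum_{(m,m')=1}b(m)b(m')\Big(\frac m{m'}\Big)^{it}=\sum_{(m,m')=1}b(m)b(m')\,e^{i\pi(y_{m'}-y_m)x}.$$

It is real by symmetry. Put $X=T\log T/4\pi$ and $W(x)=w(2\pi x/\log T)$, and define

$$\langle G\rangle=\frac1X\int W(x)G(x)\,dx,\qquad \langle G\rangle_s=\frac1X\sum_\gamma w(\gamma)\,G\Big(\frac{\gamma\log T}{2\pi}+s\Big).$$

To describe the limits of these means, take a Poisson process on $(0,1]$ with intensity $4\eta(v)^2dv/v$. Let $y=1-\sum v$ and $S=\sum v^2$, where the sums run over its points. Let $(y',S')$ be an independent copy of $(y,S)$. For $j=0,1,2$ and $0\le v\le1$, put

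$$A_j^\delta=\frac{\mathbb E\big[\psi_\delta(y,S)^2\,\psi_\delta(y',S')^2\,(y-y')^{2j}\big]}{(\mathbb E\,\psi_\delta(y,S)^2)^2},$$

$$C_j^\delta(v)=\eta(v)\,\frac{\mathbb E\big[\psi_\delta(y,S)\,\psi_\delta(y-v,S+v^2)\,\psi_\delta(y',S')^2\,(y-y')^j(y-v-y')^j\big]}{(\mathbb E\,\psi_\delta(y,S)^2)^2}.$$

The denominator is positive, since the process is empty with positive probability and $\psi(1,0)=3$.

**Lemma 3.** *There is a constant $\mathcal N_\delta>0$ such that, as $T\to\infty$, for $j=0,1,2$,*

$$\langle (F^{(j)})^2\rangle\to\mathcal N_\delta\,\pi^{2j}A_j^\delta,$$

$$\langle (F^{(j)})^2\rangle_s\to\mathcal N_\delta\,\pi^{2j}\Big(A^\delta_j-4\int_0^1C^\delta_j(v)\cos(\pi sv)\,dv\Big),$$

$$\langle 2FF'\rangle_s\to\mathcal N_\delta\cdot4\pi\int_0^1vC^\delta_0(v)\sin(\pi sv)\,dv .$$

*The left sides are bounded uniformly in $s$ and $T$.*

*Proof.* By Mertens' theorem, $\sum_pp^{-1}G(v_p)\to\int G(v)\,dv/v$ for continuous $G$ supported in $[\delta,1]$. The same holds for sums over any fixed number of primes. Tuples with a repeated prime contribute $O(\sum_{p>T^{\delta/2}}p^{-2})=o(1)$, so distinctness and coprimality conditions can be ignored.

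Let $Z=\exp\int_0^14\eta(v)^2dv/v$. Summing over the number of prime factors of $m$, we obtain, for continuous $G$,

$$\sum_mb(m)^2G(y_m)\to Z\,\mathbb E\big[\psi_\delta(y,S)^2G(y)\big], \tag{5}$$

$$\sum_{m,p}\frac{b(m)b(mp)\log p}{\sqrt p\,\log T}\,G(y_m,v_p)\to Z\int_0^1\eta(v)\,\mathbb E\big[\psi_\delta(y,S)\psi_\delta(y-v,S+v^2)G(y,v)\big]dv. \tag{6}$$

In (6), the extra prime carries the weight $\eta(v_p)v_p/p$. Set $\mathcal N_\delta=(Z\,\mathbb E\,\psi_\delta(y,S)^2)^2$.

For a reduced fraction $q=m/m'$, write $c_q=b(m)b(m')$ and $\theta_q=\pi(y_{m'}-y_m)$. Then

$$F^{(j)}(x+s)^2=\sum_{q,\tilde q}c_qc_{\tilde q}\,(\theta_q\theta_{\tilde q})^j\,e^{i(\theta_q-\theta_{\tilde q})s}\,(q/\tilde q)^{it}.$$

There are at most $T^2$ terms, their coefficients are bounded, and Lemma 2 applies to each of them. By (5), the terms $q=\tilde q$ contribute $\mathcal N_\delta\pi^{2j}A_j^\delta+o(1)$ to both means.

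In the mean over zeros we must also consider $q/\tilde q=p^{\pm1}$ and $q/\tilde q=p^{\pm2}$. The latter occurs only when $p$ moves between numerator and denominator, and contributes $O(\sum_{p>T^{\delta/2}}p^{-2})=o(1)$.

If $q/\tilde q=p$, then $\theta_q-\theta_{\tilde q}=\pi v_p$, and

$$(q,\tilde q)=\Big(\frac{mp}{m'},\frac m{m'}\Big)\quad\text{or}\quad(q,\tilde q)=\Big(\frac{m}{m'},\frac m{m'p}\Big).$$

By (5) and (6), each of these two families contributes

$$-\mathcal N_\delta\,\pi^{2j}\int_0^1C_j^\delta(v)e^{i\pi sv}dv+o(1).$$

The terms with $q/\tilde q=1/p$ give the complex conjugates. This proves the first two formulas.

The third follows from the same calculation with $j=0$ and the extra factor $i(\theta_q-\theta_{\tilde q})$. Uniform boundedness holds because the sums in (5) and (6) remain bounded when absolute values are inserted. ∎

## 4. The limit $\delta\to0$

Now take a Poisson process on $(0,1]$ with intensity $4\,dv/v$. Write $u=\sum v$, $y=1-u$ and $S=\sum v^2$. Almost surely $0<u<\infty$.

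The number $p_0=\mathbb P(u\le1)$ is positive. Indeed, with positive probability there is no point above $1/8$, and independently the points below $1/8$ have expected sum $1/2$.

**Lemma 4.** *Let $(\beta_0,\dots,\beta_4)=(1,4,40,832,32128)$. For $0\le j\le4$ and bounded measurable $G$ supported in $[0,1]$,*

$$\mathbb E[S^jG(u)]=p_0\,\frac{24\beta_j}{(2j+3)!}\int_0^1G(x)x^{2j+3}dx .$$

*Proof.* We use the Mecke formula [LP, Theorem 4.1]. For a Poisson process $\mathcal P$ of intensity $\nu$, it states that

$$\mathbb E\sum_{v\in\mathcal P}f(v,\mathcal P)=\int\mathbb Ef(v,\mathcal P\cup\{v\})\,d\nu(v).$$

It gives

$$\mathbb E[uG(u)]=4\int_0^1\mathbb E\,G(u+v)\,dv=4\int_0^1G(x)\,\mathbb P(u\le x)\,dx .$$

Thus $u$ has density $4\mathbb P(u\le x)/x$ on $(0,1]$, and so $\mathbb P(u\le x)=p_0x^4$ there. This proves the case $j=0$.

The Mecke formula also gives

$$\mathbb E[S^{j+1}G(u)]=4\int_0^1v\,\mathbb E\big[(S+v^2)^jG(u+v)\big]dv.$$

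By induction and the beta integral, the lemma holds with

$$\beta_{j+1}=4\sum_{i=0}^j\binom ji(2j-2i+1)!\,\beta_i .$$

This recursion produces the stated values. ∎

Define integers $\Psi_{imj}$ by

$$\psi(z+v,S)\,\psi(z,S+v^2)=\sum_{i,m,j}\Psi_{imj}\,z^iv^mS^j .$$

On the triangle $z,v\ge0$, $z+v\le1$, define the polynomial

$$K(z,v)=\sum_{i,m,j}\Psi_{imj}\,\frac{24\beta_j}{(2j+3)!}\,z^iv^m(1-z-v)^{2j+3}. \tag{7}$$

By Lemma 4, $K(z,v)$ is $4(1-z-v)^3$ times the conditional expectation of the product above, given $y=z+v$. In particular $K(y,0)\ge0$, and (4) gives

$$|K(z,v)|\le 48^2\cdot4(1-z-v)^3. \tag{8}$$

Put $G_r=\int_0^1K(y,0)y^rdy$, and let $\varrho(y)=K(y,0)/G_0$, a probability density on $[0,1]$. Define

$$A_j=\int_0^1\!\!\int_0^1(y-y')^{2j}\varrho(y)\varrho(y')\,dy\,dy',\qquad \Pi_j(z,v)=\int_0^1(z-y')^j(z+v-y')^j\varrho(y')\,dy',$$

$$C_j(v)=\frac1{G_0}\int_0^{1-v}K(z,v)\,\Pi_j(z,v)\,dz .$$

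We claim that, as $\delta\to0$,

$$A_j^\delta\to A_j,\qquad C_j^\delta(v)\to C_j(v)\quad\text{boundedly for }0<v\le1. \tag{9}$$

To see this, obtain the process of Section 3 from the present one by keeping each point $v$ independently with probability $\eta(v)^2$. All points $v\ge2\delta$ are kept, so its variables $(y,S)$ converge almost surely to the present ones. By Lemma 4, the events $y=0$ and $y=v$ have probability zero. Now (9) follows from (4) and dominated convergence.

## 5. The numerical inequality

Let $\ell=2/7$. For $L>0$, put $a=\pi L/2$ and

$$I_0=L-1-4L\int_0^1C_0(v)\frac{\sin av}{av}\,dv,\qquad I_1=\pi^2\Big(A_1-4\int_0^1C_1(v)\cos av\,dv\Big),$$

$$I_2=\pi^4\Big((L-1)A_2-4L\int_0^1C_2(v)\frac{\sin av}{av}\,dv\Big),\qquad I_3=\frac8L\int_0^1C_0(v)\,av\sin av\,dv .$$

Define

$$J(L)=I_0+2\kappa\ell^3I_1+\ell^4I_2-2\ell^2I_3 .$$

**Lemma 5.** $J(11/3)<-0.0005$.

*Proof.* By (7) and the beta integral,

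$$\int_0^{1-v}K(z,v)z^rdz=24\sum_{i,m,j}\frac{\Psi_{imj}\,\beta_j\,(i+r)!}{(i+r+2j+4)!}\,v^m(1-v)^{i+r+2j+4}=\sum_{n=0}^8Q_{r,n}(1-v)^{n+r+4}.$$

The rational numbers $Q_{r,n}$, rounded to five decimals, are as follows.

| $n$ | $r=0$ | $r=1$ | $r=2$ | $r=3$ | $r=4$ |
|---|---|---|---|---|---|
| 0 | 24 | 4.8 | 1.6 | 0.68571 | 0.34286 |
| 1 | 42.2 | −6.46667 | −5.70476 | −3.58571 | −2.23651 |
| 2 | −2472.2 | −417 | −117.84286 | −43.02381 | −18.39143 |
| 3 | 9988.29524 | 1730.31905 | 503.43968 | 190.10127 | 84.50773 |
| 4 | −15328.43333 | −2491.87513 | −690.60582 | −251.00046 | −108.23118 |
| 5 | 11146.22116 | 1646.05026 | 422.22338 | 143.80134 | 58.62404 |
| 6 | −3800.86635 | −502.82253 | −117.90332 | −37.21730 | −14.20282 |
| 7 | 412.39796 | 48.68002 | 10.40983 | 3.04269 | 1.08701 |
| 8 | 37.29875 | 3.86029 | 0.73066 | 0.19079 | 0.06142 |

The column sums are the numbers $G_r$. We have $G_0=48.91343\ldots$, and the moments $e_r=G_r/G_0$ are, to within $10^{-7}$,

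$$e_1=0.3178123,\quad e_2=0.1297555,\quad e_3=0.0612208,\quad e_4=0.0319161 .$$

Consequently

$$A_1=2(e_2-e_1^2)<0.057503,\qquad A_2=2e_4-8e_1e_3+6e_2^2<0.009198 .$$

With $U=z(z+v)$ and $V=2z+v$, we have

$$\Pi_0=1,\qquad \Pi_1=U-e_1V+e_2,\qquad \Pi_2=U^2-2e_1UV+e_2(V^2+2U)-2e_3V+e_4 .$$

These data determine the polynomials $C_j$. Take $a=11\pi/6$ and put

$$M_{j,k}=\frac{a^{2k}}{(2k)!}\int_0^1C_j(v)v^{2k}dv .$$

Each $M_{j,k}$ is a finite sum, evaluated using $\int_0^1v^{2k}(1-v)^ndv=(2k)!\,n!/(n+2k+1)!$. The values, to within $10^{-6}$, are as follows.

| $k$ | $M_{0,k}$ | $M_{1,k}$ | $M_{2,k}$ |
|---|---|---|---|
| 0 | 0.211884 | 0.009131 | 0.001415 |
| 1 | 0.105614 | 0.002774 | 0.000448 |
| 2 | 0.020703 | 0.000603 | 0.000047 |
| 3 | 0.000921 | 0.000187 | −0.000011 |
| 4 | −0.000413 | 0.000051 | −0.000005 |
| 5 | −0.000108 | 0.000009 | −0.000001 |
| 6 | −0.000015 | 0.000001 | 0.000000 |
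| 7 | −0.000001 | 0.000000 | 0.000000 |
| 8 | 0.000000 | 0.000000 | 0.000000 |

Since $|\Pi_j|\le1$ and $48^2/G_0<50$, the bound (8) gives $|M_{j,k}|\le1200\,a^{2k}/(2k+5)!$. Therefore

$$\sum_{k\ge9}|M_{j,k}|<2.5\cdot10^{-6},\qquad\sum_{k\ge9}2k|M_{j,k}|<4.5\cdot10^{-5}.$$

Expanding the trigonometric functions, and allowing for both the rounding errors and these tails, we obtain

$$\int_0^1C_0\frac{\sin av}{av}\,dv=\sum_k\frac{(-1)^kM_{0,k}}{2k+1}>0.180648,\qquad \int_0^1C_1\cos av\,dv=\sum_k(-1)^kM_{1,k}>0.0068,$$

$$\int_0^1C_2\frac{\sin av}{av}\,dv=\sum_k\frac{(-1)^kM_{2,k}}{2k+1}>0.001273,\qquad \int_0^1C_0\,av\sin av\,dv=\sum_k(-1)^{k-1}2kM_{0,k}>0.1362 .$$

Hence

$$I_0<0.01717,\qquad I_1<0.2991,\qquad I_2<0.571,\qquad I_3>0.2971,$$

and so

$$J(11/3)<0.01717+0.02693+0.00381-0.04850<-0.0005.\qquad∎$$

The classical Montgomery–Odlyzko criterion is $I_0<0$. It fails here, since $I_0\approx0.0171$.

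## 6. Detecting large gaps

By Lemma 5 and continuity, we may fix $L>11/3$ with $J(L)<0$. Let $J_\delta(L)$ be the same expression with $A_j^\delta$ and $C_j^\delta$ in place of $A_j$ and $C_j$. By (9), we may then fix $\delta$ with $J_\delta(L)<0$.

Put $c=L/2$, $x_n=\gamma_n\log T/2\pi$, and

$$E=F^2+\ell^4F''^2,\qquad Y_\pm=\kappa\ell^3F'^2\mp2\ell^2FF' .$$

Let $\mathcal I$ be the set of $n$ with $T\le\gamma_n\le\gamma_{n+1}\le2T$. For $n\in\mathcal I$ define, using an oriented integral,

$$\Delta_n=\int_{x_{n+1}-c}^{x_n+c}E\,dx+Y_+(x_n+c)+Y_-(x_{n+1}-c).$$

**Lower bounds for $\Delta_n$.** If $x_{n+1}-x_n\le L$, then $\Delta_n\ge0$ by Lemma 1. This includes the case of a multiple zero.

If $x_{n+1}-x_n>L$, drop the nonnegative terms $\kappa\ell^3F'^2$ and use $(FF')'\ge FF''$. This gives

$$\Delta_n\ \ge\ -\int_{x_n+c}^{x_{n+1}-c}\big(E-2\ell^2(FF')'\big)dx\ \ge\ -\int_{x_n}^{x_{n+1}}(F-\ell^2F'')^2dx. \tag{10}$$

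**The mean of $\Delta_n$.** For every $n\in\mathcal I$,

$$\Delta_n=\Big(\int_{x_n}^{x_n+c}E+Y_+(x_n+c)\Big)+\Big(\int_{x_{n+1}-c}^{x_{n+1}}E+Y_-(x_{n+1}-c)\Big)-\int_{x_n}^{x_{n+1}}E .$$

Multiply by $W(x_n)/X$ and sum over $\mathcal I$. By (3) and Littlewood's theorem, we may replace $W(x_n)$ by $W(x_{n+1})$ in the second bracket, and by $W(x)$ in the last integral. The total error is $O(T^{\delta-1})$. This is because $E$ and $|Y_\pm|$ are $O(F^2+F'^2+F''^2)$, whose means are bounded by Lemma 3.

Since $F^{(j)}\ll T$, the sums and the integral may be extended to the whole line with negligible error. Lemma 3 now yields

$$\frac1X\sum_{n\in\mathcal I}W(x_n)\Delta_n=\int_{-c}^c\langle E\rangle_s\,ds-\langle E\rangle+\langle Y_+\rangle_c+\langle Y_-\rangle_{-c}+o(1)=\mathcal N_\delta J_\delta(L)+o(1).$$

Here the terms involving $E$ produce $I_0+\ell^4I_2$, and those involving $Y_\pm$ produce $2\kappa\ell^3I_1-2\ell^2I_3$.

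Let $\mathcal G$ be the union of the intervals $(x_n,x_{n+1})$, $n\in\mathcal I$, whose length exceeds $L$. Since $J_\delta(L)<0$ and $W\le1$, we conclude from (10) that

$$\int_{\mathcal G}(F-\ell^2F'')^2dx\gg X \tag{11}$$

for all large $T$. In particular $\mathcal G$ is nonempty, which proves $\lambda\ge L>11/3$.

## 7. A positive proportion

**Lemma 6.** *For $j=0,1,2$ we have $\int_T^{2T}F^{(j)}(t\log T/2\pi)^4\,dt\ll T$.*

*Proof.* Choose a real $\eta_0\in C_c^\infty(0,1)$ equal to $1$ on $[\delta,1-\delta]$, and put

$$P(t)=\sum_p\eta_0(v_p)p^{-1/2+it}.$$

We first show that, for each fixed positive integer $k$,

$$\int_{T/2}^{3T}|P(t)|^{2k}dt\ll_kT. \tag{12}$$

Let $\Phi(z)=\int\eta_0(v)e^{ivz}dv/v$, and apply (1) to $g(z)=\Phi\big(\frac12(t+z)\log T\big)$. The prime-power sum, including its factor $1/2\pi$, equals $P(t)+O(1)$. The terms $g(\pm i/2)$ and the integral are $O(1)$, by the rapid decay of $\Phi$.

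Using the symmetry $\gamma\mapsto-\gamma$ and the bound $N(t+1)-N(t)\ll\log(t+2)$, we obtain, for $T/2\le t\le3T$,

$$|P(t)|\ll1+\sum_\gamma\frac1{(1+|t-\gamma|\log T)^2}\ll1+\sum_{|n|\le2\log T}\frac{N\big(t+\frac{n+1}{\log T}\big)-N\big(t+\frac n{\log T}\big)}{1+n^2}.$$

Now (12) follows from (2) and Minkowski's inequality.

Next, sort the terms of $F^{(j)}$ by the numbers of prime factors of $m$ and $m'$. Apart from a constant, this writes $F^{(j)}$ as a sum of boundedly many expressions

$$\sum_{p_1,\dots,p_d\ \mathrm{distinct}}G(v_{p_1},\dots,v_{p_d})\prod_{n=1}^dp_n^{-1/2+i\varepsilon_nt}.$$

Here $d\le2/\delta$ and $\varepsilon_n=\pm1$. The function $G$ is smooth, independent of $T$, and supported in $[\delta,1-\delta]^d$. By Fourier inversion, there is a rapidly decreasing function $\tilde G$ such that

$$G(\mathbf v)=\prod_{n=1}^d\eta_0(v_n)\int_{\mathbb R^d}\tilde G(\boldsymbol\tau)e^{i\boldsymbol\tau\cdot\mathbf v}d\boldsymbol\tau .$$

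The range $|\boldsymbol\tau|>\sqrt T$ contributes $O(1)$ by trivial estimation.

For the remaining $\boldsymbol\tau$, remove the distinctness condition by inclusion–exclusion over partitions of $\{1,\dots,d\}$. A block of size at least two gives a factor $O(\sum_p|\eta_0(v_p)|/p)=O(1)$. A singleton gives a factor $P(\varepsilon_nt+2\tau_n/\log T)$.

We have $P(-t)=\overline{P(t)}$. Hölder's inequality and (12) therefore show that each resulting product has $L^4[T,2T]$ norm $O(T^{1/4})$, uniformly in $\boldsymbol\tau$. Integrating against $|\tilde G|$ proves the lemma. ∎

*Proof of the Theorem.* By (11), Cauchy–Schwarz and Lemma 6, we have $X\ll|\mathcal G|^{1/2}X^{1/2}$. Hence $|\mathcal G|\gg X$.

Let $R$ be the number of $n\in\mathcal I$ with $x_{n+1}-x_n>L$. By Cauchy–Schwarz and (2),

$$X^2\ll|\mathcal G|^2\le R\sum_{n\in\mathcal I}(x_{n+1}-x_n)^2\ll RX .$$

Thus $R\gg X\gg T\log T$. ∎

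## References

[BH] A. Bondarenko and W. Heap, *Half-sized gaps between zeros of the Riemann zeta function*, arXiv:2610.26038.

[Br] J. Bredberg, *Large gaps between consecutive zeros, on the critical line, of the Riemann zeta-function*, arXiv:1101.3197.

[Bu] H. M. Bui, *Large gaps between consecutive zeros of the Riemann zeta-function. II*, arXiv:1305.4068.

[BM] H. M. Bui and M. B. Milinovich, *Gaps between zeros of the Riemann zeta-function*, Q. J. Math. 69 (2018).

[DP] B. Durkan and A. Pearce-Crump, *Small and large gaps between zeros of Dirichlet L-functions*, arXiv:2610.28527.

[FW] S. Feng and X. Wu, *On gaps between zeros of the Riemann zeta-function*, J. Number Theory 132 (2012).

[GG] D. A. Goldston and S. M. Gonek, *A note on S(t) and the zeros of the Riemann zeta-function*, Bull. London Math. Soc. 39 (2007).

[Ha] R. R. Hall, *A new unconditional result about large spaces between zeta zeros*, Mathematika 52 (2005).

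[In] S. Inoue, *Small gaps between consecutive zeros of the Riemann zeta-function*, arXiv:2604.05733.

[LP] G. Last and M. Penrose, *Lectures on the Poisson Process*, Cambridge University Press, 2017.

[MO] H. L. Montgomery and A. M. Odlyzko, *Gaps between zeros of the zeta function*, in Topics in Classical Number Theory, Colloq. Math. Soc. János Bolyai 34, 1984.

[Ti] E. C. Titchmarsh, *The Theory of the Riemann Zeta-Function*, 2nd ed., revised by D. R. Heath-Brown, Oxford University Press, 1986.

[Wu] X. Wu, *A note on the distribution of gaps between zeros of the Riemann zeta-function*, Proc. Amer. Math. Soc. 142 (2014).
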